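\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{ithm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\sss}{\mathrm{ss}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PGSp}{PGSp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\GU}{GU}
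\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}

\title[Motives of self-dual automorphic representations]{On the motives of self-dual automorphic representations and of Hilbert-Siegel modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We attach a Grothendieck motive of rank $n$ over $F$ to every polarizable, regular algebraic, cuspidal representation of $\GL_n$, for $n$ odd and $F$ any totally real or CM field. This is the existence statement in Clozel's conjecture. The construction also applies to Galois representations which are only potentially automorphic, and shows that they are realizations of motives over their field of definition. It rests on a descent of the motives of unitary Shimura varieties along arbitrary Galois extensions. By a second method we construct, under a parity condition which holds in every regular weight, the rank four spin motive of a genus two Hilbert-Siegel eigenform of general type and trivial central character, as a Grothendieck motive over the totally real field. For symplectic representations of higher rank, the same method gives motives in the sense of Andr\'e.
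\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Background: the motive of a cuspidal representation}
Let $F$ be a totally real or CM field, and let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_F)$. Assume that $\pi$ is \emph{polarizable}, i.e.\ conjugate self-dual up to a twist, in the sense of \cite[2.1]{BLGGT}. For each isomorphism $\iota:\Qb_\ell\simeq\C$ there is then a semisimple Galois representation $r_\iota(\pi)$ of dimension $n$. Clozel \cite{Clo90} conjectured that these representations come from a motive. We will say that a motive $M$ over $F$, with coefficients in a number field, is a \emph{motive for $\pi$} if
\[
H_\iota(M)^{\sss}\simeq r_\iota(\pi)\qquad\text{for every }\ell\text{ and every }\iota .
\]
Such a motive has rank $n$, the expected Hodge numbers, and the Euler factors of $L(\pi,s-\frac{n-1}{2})$ at all finite places (Remark \ref{rem:euler}).

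For $n=2$, the basic results are those of Scholl \cite{Sch90} and of Blasius and Rogawski \cite{BR93}. In higher rank, the cohomology of unitary Shimura varieties contains $r_\iota(\pi)$, up to a twist and a multiplicity, when $F$ is a suitable CM field and $\pi$ satisfies suitable local conditions \cite{Clo91,HT01,Shi11}. The general $r_\iota(\pi)$ is obtained from these cases by patching over infinitely many extensions of $F$, and sometimes by $\ell$-adic approximation. Neither operation is available for motives. In particular, for $F$ totally real the motive of $\pi$ has remained conjectural in general; see for instance \cite{BG}. Our first result constructs it in odd rank.

\begin{ithm}[Corollary \ref{cor:clozel}]\label{thm1}
Let $F$ be totally real or CM and let $n$ be odd. Every polarizable, regular algebraic, cuspidal representation of $\GL_n(\A_F)$ has a Grothendieck motive over $F$.
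\end{ithm}

There is no condition on the weight or on the ramification, and the projector defining the motive is an algebraic cycle. The theorem applies, for example, to the standard $L$-function of a Siegel or Hilbert-Siegel eigenform of general type and of any genus (Corollary \ref{cor:standard}).

\subsection*{The role of the automorphisms of the field}
The proof does not need automorphy over $F$ itself.

\begin{ithm}[Theorem \ref{thm:odd}]\label{thm2}
Let $F$ be totally real or CM, and let $\rho$ be a polarized $\ell$-adic representation of $G_F$ of odd dimension. Suppose that $\rho$ is irreducible and automorphic over some finite Galois extension of $F$ which is totally real or CM. Then $\rho$ is the realization of a Grothendieck motive over $F$.
\end{ithm}

Combined with the potential automorphy theorems of \cite{BLGGT,PT15}, this gives a motive under purely Galois-theoretic hypotheses (Corollary \ref{cor:FM}). The Fontaine-Mazur conjecture asks that $\rho$ be a subquotient of the cohomology of a variety. This property descends along finite extensions, by restriction of scalars. Being the realization of a motive does not descend formally: one needs an algebraic cycle whose existence is an instance of the Tate conjecture. For abelian varieties it is provided by Faltings' theorem, as in \cite{Tay02}.

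We obtain this cycle from the moduli problem. Let $K$ be a large CM field, Galois over $F$. An automorphism $\tau$ of $K$ transforms an abelian variety with $K$-action into another one, and hence transforms a unitary Shimura variety over $K$ into that of another hermitian space. In general no admissible hermitian space is invariant under $\Gal(K/F)$. In odd dimension, however, the two spaces become isometric over the finite ad\`eles after multiplication by a totally positive number, and the polarization absorbs this number. The resulting isomorphisms need not satisfy any cocycle condition. We only use them to show that a motive of rank exactly $n$ is isomorphic to its conjugates, and this is enough for descent.

The use of complex conjugation in this way is close to Taylor's work \cite{Tay12} on the image of complex conjugation in odd rank; see also \cite{MS81}. The passage from isomorphic conjugates to a summand of the restriction of scalars is Ribet's argument for $\Q$-curves \cite{Rib92}. The cohomology of the Shimura varieties is taken from Shin \cite{Shi11}.

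\subsection*{Parity and the spin motive}
Let now $F$ be totally real of degree $d$. Cavicchi \cite{Cav}, following Wildeshaus \cite{Wil19} for $d=1$, attached to a genus two Hilbert-Siegel eigenform of regular weight a Grothendieck motive over $\Q$, which has rank $4^d$ in the general case. He ends his paper with the expectation that it is a tensor product of motives of rank four over $F$, and observes that no construction of the latter is known. We construct these motives of rank four.

\begin{ithm}[Corollary \ref{cor:spin}]\label{thm3}
Assume $d>1$. Let $\pi$ be a cuspidal representation of $\PGSp_4(\A_F)$ of general type, in the discrete series of weight $(k_{1,\sigma},k_{2,\sigma})_\sigma$ at infinity. Suppose that $d$ is odd, or that $k_{2,\sigma}\neq0$ for some $\sigma$, or that $\pi$ is square integrable at some finite place. Then there is a Grothendieck motive $M$ of rank four over $F$ such that $L(M,s)=L(\pi,\mathrm{spin},s-\frac32)$.
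\end{ithm}

The second alternative holds for every weight satisfying the criterion of \cite{Cav} for the absence of weights $0$ and $1$ in the boundary. We find $M$ in the endoscopic cohomology of a Shimura variety for $\SO(5,2)$, whose reflex field is $F$. The idea of correcting a parity by an auxiliary endoscopic summand comes from \cite{BR93,Shi11}, where the groups are unitary and the reflex field is CM. For forms with a Steinberg component, the Galois representation was realized geometrically in \cite{Sor10,KS23}. We identify it by the congruence relation, in the spirit of \cite{Nek18}.

The method applies to symplectic representations of any even rank (Theorem \ref{thm:sympl}), but beyond rank four we only prove that the projector is motivated in the sense of Andr\'e. Let us state the other limits of the paper. We do not prove that the motive of \cite{Cav} is the tensor induction of ours. We do not lift our motives to Chow motives. We obtain no spin motive when all three alternatives of Theorem \ref{thm3} fail.

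\subsection*{Organisation of the paper}
Section \ref{sec:prelim} contains the descent criterion and the construction of motives from Shimura varieties. Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec:odd}, which does not use the endoscopic classification. Section \ref{sec:sympl} treats symplectic representations. It uses that classification \cite{Art13,AGIKMS,Ish}, and hence the weighted fundamental lemma, for which see the recent preprint \cite{HD}. Section \ref{sec:appl} gives the applications.

\subsection*{Notations}
We write $\Qb$ for the algebraic closure of $\Q$ in $\C$, $G_F$ for the absolute Galois group of $F$, $F^+$ for its maximal totally real subfield and $c$ for complex conjugation. The cyclotomic character is $\epsilon$; it has Hodge-Tate weight $-1$. Frobenius elements are geometric, and $r_\iota(\pi)$ corresponds to $\pi|\det|^{(1-n)/2}$. A polarized representation $\rho$ satisfies $\rho^c\simeq\rho^\vee\otimes\mu$ for a character $\mu$ of $G_{F^+}$. Outside Corollary \ref{cor:FM}, this is all that we use of the notion.

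A \emph{Grothendieck motive} over $F$ is a triple $(Y,e,t)$, where $Y$ is smooth and projective over $F$, $e$ is an idempotent algebraic correspondence modulo homological equivalence, and $t\in\Z$. An \emph{Andr\'e motive} is defined in the same way with $e$ motivated \cite{And96}. Coefficients are in $\Qb$, so that each motive has coefficients in some number field. The realization $H_\iota(M)$ is formed by means of $\iota^{-1}:\Qb\to\Qb_\ell$.

\section{The descent criterion and the motives of Shimura varieties}\label{sec:prelim}

\noindent This section collects the general tools: a criterion for descending a motive, the passage from one realization to all of them, and the motives cut out by Hecke operators.

\subsection{A criterion for descent}

\begin{lemma}\label{lem:descent}
Let $K/F$ be a finite Galois extension of number fields, with group $\Gamma$. Let $\rho$ be a representation of $G_F$ whose restriction to $G_K$ is irreducible. Let $M$ be a Grothendieck motive over $K$ such that $H_\iota(M)\simeq\rho|_{G_K}$ and $\tau^*M\simeq M$ for every $\tau\in\Gamma$. Then $\rho$ is the realization of a Grothendieck motive over $F$.
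\end{lemma}

\begin{proof}
Let $N$ be the motive obtained by viewing the variety underlying $M$ as a variety over $F$. Then $H_\iota(N)=\rho\otimes\Qb_\ell[\Gamma]$, and
\[
\End(N)=\Hom(N_K,M)=\bigoplus_{\tau\in\Gamma}\Hom(\tau^*M,M)
\]
has dimension at least $|\Gamma|$. By comparison with Betti cohomology, the map
\[
\End(N)\otimes_{\Qb}\Qb_\ell\longrightarrow\End_{G_F}\bigl(\rho\otimes\Qb_\ell[\Gamma]\bigr)
\]
is injective. Its target is $\Qb_\ell[\Gamma]^{\mathrm{op}}$ by Schur's lemma, so it is bijective. The projector onto the $\Gamma$-invariants is a central idempotent of the target. As $\Qb$ is algebraically closed, this idempotent belongs to $\End(N)$. Its image has realization $\rho$.
\end{proof}

\subsection{Realizations}
Let $F$ be totally real or CM, and let $\pi$ be polarizable, regular algebraic and cuspidal. We use the following facts.
\begin{enumerate}
\item[(R1)] There is an $\iota$ for which $r_\iota(\pi)$ is irreducible \cite[Thm.~1.7]{PT15}.
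\item[(R2)] If $N$ is a Grothendieck motive and $H_\iota(N)^{\sss}\simeq r_\iota(\pi)^{\oplus a}$ for one $\iota$, then the same holds for every $\iota$. Indeed, at almost all places the characteristic polynomial of Frobenius on $H_\iota(N)$ is independent of $\iota$ by \cite[Thm.~2]{KM74}, and one applies Chebotarev's theorem.
\item[(R3)] Every de Rham character of $G_F$ is the realization of a Grothendieck motive. If its infinity type is a power of the norm, in particular if $F$ is totally real, a Tate twist of an Artin motive will do. If $F$ is CM, the infinity type is an integral combination of CM types. Up to a character of finite order, the character is then a product of characters of CM abelian varieties over $F$ and of their inverses \cite[Ch.~I, \S4]{Sch88}.
\end{enumerate}

\begin{remark}\label{rem:euler}
Let $M$ be a motive for $\pi$. Its Hodge numbers are given by the Hodge-Tate weights of $r_\iota(\pi)$. Let $v\nmid\ell$. The Weil-Deligne representation of $r_\iota(\pi)$ at $v$ is pure and corresponds to $\pi_v$, by \cite{Car12} (see \cite[Thm.~2.1.1]{BLGGT}). Purity of a given weight passes to summands and to extensions, so the Weil-Deligne representation of $H_\iota(M)$ is pure as well. By \cite[Lemma~1.4]{TY07}, the two have the same Frobenius semisimplification. Hence $L_v(M,s)=L(\pi_v,s-\frac{n-1}2)$.
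\end{remark}

\subsection{The motives cut out by Hecke operators}\label{ss:hecke}
Consider a Shimura datum of Hodge type, with group $G$ and symplectic representation $H$, whose varieties $X_U$ are projective. In the PEL case, $X_U$ may be taken to be the moduli scheme, which is a finite union of copies of the canonical model. For $U$ small enough, there is an abelian scheme $\mathcal A\to X_U$. Let $T$ be a tensor product of copies of $H_{\Qb}$, of its dual, and of a power of the similitude character. We denote a representation and its local system by the same letter.

The projectors of \cite{DM91} cut out of a fibre power of $\mathcal A$ a Grothendieck motive with realization $H^*(X_U,T)$. The Hecke operators act on it by algebraic correspondences, given by isogenies. Call a $G$-morphism between two such tensor spaces \emph{algebraic} if it is induced by a relative cycle. For PEL data of type A every $G$-morphism is algebraic: it is generated by permutations, endomorphisms of $\mathcal A$ and the polarization \cite{Anc15}.

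Let $\xi$ be the image of an algebraic projector of $T$, and let $\pi_f$ be an irreducible representation of $G(\A_f)$ with $\pi_f^U\ne0$. By Matsushima's formula, the Hecke algebra acts semisimply on $H^*(X_U,\xi)$. If $\pi_f^U$ occurs there, a primitive idempotent of this type in the image of the Hecke algebra defines a Grothendieck motive $M(\pi_f,\xi)$. Its realization is
\begin{equation}\label{eq:R}
R(\pi_f,\xi):=\Hom_{G(\A_f)}\bigl(\pi_f,\varinjlim_U H^*(X_U,\xi)\bigr).
\end{equation}
Primitive idempotents of the same type are conjugate. So the isomorphism class of $M(\pi_f,\xi)$ depends neither on the idempotent nor on $U$. For PEL data of type A, it depends only on the isomorphism classes of $\pi_f$ and $\xi$, and it is defined for every irreducible $\xi$.

\section{The descent of the motives of unitary Shimura varieties}\label{sec:odd}

\noindent In this section we prove the main result in odd rank.

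\subsection{Statement of the main result}

\begin{theorem}\label{thm:odd}
Let $F$ be totally real or CM, let $n$ be odd, and let $\rho:G_F\to\GL_n(\Qb_\ell)$ be polarized. Let $F'/F$ be a finite Galois extension, with $F'$ totally real or CM. Suppose that $\rho|_{G_{F'}}$ is irreducible and isomorphic to $r_\iota(\pi')$, for a polarizable, regular algebraic, cuspidal representation $\pi'$ of $\GL_n(\A_{F'})$. Then $\rho\simeq H_\iota(M)$ for a Grothendieck motive $M$ over $F$.
\end{theorem}

\begin{corollary}\label{cor:clozel}
For $n$ odd, every polarizable, regular algebraic, cuspidal representation $\pi$ of $\GL_n(\A_F)$ has a Grothendieck motive over $F$.
\end{corollary}

\begin{proof}
Choose $\iota$ by (R1), apply the theorem to $r_\iota(\pi)$ with $F'=F$, and conclude by (R2).
\end{proof}

The proof of the theorem occupies the rest of the section. By (R3), we may assume $n\geq3$.

\subsection{Shin's theorem}\label{ss:shin}
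Let $K$ be a CM field containing an imaginary quadratic field $K_0\neq\Q(\sqrt{-1}),\Q(\sqrt{-3})$, and assume $K^+\ne\Q$. Call a rational prime \emph{split} if every place of $K^+$ above it splits in $K$. Let $\Pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_K)$ with $\Pi^\vee\simeq\Pi\circ c$. We assume:
\begin{equation}\label{eq:split}
\text{every rational prime above which $K$ or $\Pi$ is ramified is split.}
\end{equation}
In particular, $K/K^+$ is unramified at all finite places.

By \cite[Lemma~5.1]{Shi11}, there is a hermitian space $(V,h)$ of dimension $n$ over $K$, of signature $(1,n-1)$ at one infinite place and $(0,n)$ at the others, whose unitary group $G^1$ is quasi-split at all finite places. Put $\langle x,y\rangle=\Tr_{K/\Q}(\delta h(x,y))$, with $\delta\in K_0$ non-zero and purely imaginary. Let $G$ be the $\Q$-group of $K$-linear similitudes of this form, and let $\nu:G\to\Gm$ be the multiplier. The centre of $G$ is $Z=\{z\in K^\times: z\bar z\in\Gm\}$. Since $n$ is odd, the element $\det(g)\nu(g)^{(1-n)/2}$ of $Z$ has the same multiplier as $g$. Hence
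\begin{equation}\label{eq:ZG}
G(\A_f)=Z(\A_f)\,G^1(\A_f).
\end{equation}

The associated moduli scheme $X_U$ is smooth and projective over $K$. Its points over a $K$-scheme $S$, with structure map $s:K\to\mathcal O_S$, are the isogeny classes of quadruples $(A,i,\lambda,\eta)$, where:
\begin{itemize}
\item $A$ is an abelian scheme of dimension $n[K^+:\Q]$, and $i:K\to\End(A)\otimes\Q$ is an action;
\item the summand of $\mathrm{Lie}(A)$ on which $K_0$ acts through $s$ has rank one, and $K$ acts on it through $s$;
\item $\lambda$ is a polarization, up to $\Q_{>0}^\times$, whose Rosati involution induces $c$ on $K$;
\item $\eta$ is a $U$-orbit of $K$-linear similitudes from $V\otimes\A_f$ to the rational Tate module of $A$.
\end{itemize}

\begin{theorem}[{\cite[Thm.~6.4, Cors.~6.5 and 6.8, Lemmas~7.1 and 7.2]{Shi11}}]\label{thm:shin}
There are an algebraic Hecke character $\psi$ of $K_0$, ramified only above split primes, and an irreducible representation $\xi$ of $G$, with the following properties.
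\begin{enumerate}
\item The character $\psi^c/\psi$ is the restriction to $\A_{K_0}^\times$ of the central character of $\Pi$. The representation $\psi\otimes\Pi$ of $G(\A_{K_0})\simeq\A_{K_0}^\times\times\GL_n(\A_K)$ is cohomological for the base change of $\xi$.
\item Let $\mathcal R$ be the set of representations $\pi_f$ which occur in the cohomology of $\xi$, are unramified wherever $K$, $\psi$ and $\Pi$ are, and have base change $(\psi\otimes\Pi)_f$. Then each $R(\pi_f,\xi)$ lies in degree $n-1$, and
\[
\bigoplus_{\pi_f\in\mathcal R}R(\pi_f,\xi)^{\sss}\simeq\bigl(r_\iota(\Pi^\vee)\otimes\chi_\psi|_{G_K}\bigr)^{\oplus C_G}.
\]
Here $C_G$ is the product of the Tamagawa number of $G$ and $|\ker^1(\Q,G)|$. The character $\chi_\psi$ of $G_{K_0}$ is the one attached to $\psi$, up to conjugation, inversion and a Tate twist.
\end{enumerate}
\end{theorem}

The normalization of $\chi_\psi$ will play no role. From now on, we assume that $r_\iota(\Pi^\vee)$ is irreducible, and we fix $\pi_f\in\mathcal R$.

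\subsection{The rank of the motive}

\begin{lemma}\label{lem:twist}
Let $\chi$ be a character of finite order of $\A_f^\times/\Q_{>0}^\times$, viewed also as a character of $G_\Q$. Then $M(\pi_f\otimes\chi\circ\nu,\xi)$ is the tensor product of $M(\pi_f,\xi)$ and of the Artin motive of $\chi^{\pm1}|_{G_K}$.
\end{lemma}

\begin{proof}
The multiplier of $\eta$ defines a morphism from $X_U$ to the finite \'etale $K$-scheme
\[
\Q^\times_{>0}\backslash\mathrm{Isom}(\A_f,\A_f(1))/\nu(U).
\]
On this scheme $G(\A_f)$ acts through $\nu$, and $G_K$ acts through the cyclotomic character. For $U$ small, choose on it a non-zero function which transforms by $\chi$. Multiplication by this function is an invertible algebraic correspondence over a cyclotomic extension of $K$. It twists the Hecke action by $\chi\circ\nu$, and $G_K$ acts on it through $\chi^{\pm1}$.
\end{proof}

\begin{proposition}\label{prop:rank}
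We have $R(\pi_f,\xi)\simeq r_\iota(\Pi^\vee)\otimes\chi_\psi|_{G_K}$.
\end{proposition}

\begin{proof}
By Kottwitz's formula for the Tamagawa number \cite{Kot88}, $C_G$ is the order of $\pi_0(Z(\widehat G)^{G_\Q})$. This is the order of the torsion subgroup of the coinvariants $\pi_1(G)_{G_\Q}$. There is an exact sequence
\[
0\to\pi_1(G^1)\to\pi_1(G)\to\Z\to0,
\]
and $\pi_1(G^1)$ is induced from the sign character of $\Gal(K/K^+)$. Its coinvariants are therefore $\Z/2\Z$, and $C_G\leq2$.

Let $\chi_0$ be the quadratic character of $K_0/\Q$. Twisting by $\chi_0\circ\nu$ does not affect base change to $K_0$. Hence $\pi_f\otimes\chi_0\circ\nu$ belongs to $\mathcal R$, by Lemma \ref{lem:twist}. Let $p$ be a prime ramified in $K_0$. By \eqref{eq:split}, the map $\nu:Z(\Q_p)\to\Q_p^\times$ is surjective. So $\pi_f$ and its twist have different central characters. The sum in Theorem \ref{thm:shin} has thus at least two non-zero terms, while its length is at most two. Each term is therefore irreducible.
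\end{proof}

\subsection{The conjugates of the motive}
Let $\tau$ be an automorphism of $K$ such that $\tau(K_0)=K_0$ and $\Pi\circ\tau\simeq\Pi$. It commutes with $c$.

\begin{lemma}\label{lem:theta}
There are a totally positive element $b\in K^+$ and a $\tau$-semilinear automorphism $\theta$ of the $\A_f$-module $V\otimes\A_f$ such that $\langle\theta x,\theta y\rangle=\langle bx,y\rangle$.
\end{lemma}

\begin{proof}
Choose a $\tau$-semilinear bijection $\theta_0$ of $V$. As $\tau(\delta)=\pm\delta$, we have
\[
\langle\theta_0x,\theta_0y\rangle=\Tr_{K/\Q}(\delta h'(x,y)),\qquad h'(x,y):=\pm\tau^{-1}h(\theta_0x,\theta_0y).
\]
The form $h'$ is hermitian, and $\det h'=\pm\tau^{-1}(\det h)$ modulo norms. Write $(a)_v$ for the norm residue symbol of $K/K^+$. For $v$ finite, $(-1)_v=1$, because $K/K^+$ is unramified. The elements $\det h$ and $\tau^{-1}(\det h)$ are negative at the same number of real places. So the product formula gives
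\[
\prod_{v\nmid\infty}(\det h'/\det h)_v=1 .
\]
By class field theory, there is a totally positive $b$ with $(b)_v=(\det h'/\det h)_v$ for all finite $v$. Since $n$ is odd, $bh$ and $h'$ have the same determinant modulo norms at each finite place. They are thus isometric there. At almost all places a fixed lattice is self-dual for both forms, and the isometry can be chosen to preserve it. We get an isometry $u$ from $bh$ to $h'$ over $\A_f$, and we put $\theta=\theta_0u$.
\end{proof}

The formula $\alpha(g)=\theta^{-1}g\theta$ defines an automorphism of $G_{\A_f}$. It preserves $\nu$, and it acts on $Z$ by $\tau^{-1}$.

\begin{lemma}\label{lem:invariance}
We have $\xi\circ\alpha\simeq\xi$. Moreover $\pi_f\circ\alpha\simeq\pi_f\otimes\chi\circ\nu$, for a character $\chi$ of finite order of $\A_f^\times/\Q_{>0}^\times$ such that $\chi^2|_{G_{K_0}}=1$.
\end{lemma}

\begin{proof}
Over an algebraically closed field, $V$ is the sum of its eigenspaces $V_\varphi$, indexed by the embeddings $\varphi$ of $K$. The map $\theta$ carries $V_{\varphi\tau}$ onto $V_\varphi$. The highest weight of $\xi$ on the factor $\GL(V_\varphi)$ of $G^1$ is determined by the infinitesimal character of $\Pi$ at $\varphi$. Hence $\xi$ and $\xi\circ\alpha$ agree on $G^1$. They also agree on the scalars $\Gm$, and these two subgroups generate $G$.

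By \eqref{eq:ZG}, the restriction of $\pi_f$ to $G^1(\A_f)$ is irreducible. Write it as $\bigotimes_v\pi_v$, over the finite places of $K^+$. If $v$ splits as $w\bar w$, then $\pi_v$ is the representation $\Pi_w$ of $\GL(V_w)$. If $v$ is inert, it does not lie above a split prime. Then $\pi_v$ is unramified, with base change $\Pi_v$. This determines $\pi_v$. Indeed, unramified base change is injective, and all hyperspecial subgroups are conjugate, because a unitary group of odd dimension surjects onto the points of its adjoint group. Both descriptions are compatible with transport by $\theta$. As $\Pi\circ\tau\simeq\Pi$, the representations $\pi_f$ and $\pi_f\circ\alpha$ have isomorphic restrictions to $G^1(\A_f)$.

Let $\omega$ be the central character of $\pi_f$, and put $\omega'=(\omega\circ\tau^{-1})/\omega$. On $Z(\Q)$, the character $\omega$ is determined by $\xi$. So $\omega'$ is a character of the compact group $Z(\A_f)/Z(\Q)$. By the preceding paragraph, it is trivial on the kernel of $\nu$. By Hasse's norm theorem, $\nu(Z(\A_f))\cap\Q_{>0}^\times=\nu(Z(\Q))$. Hence $\omega'=\chi\circ\nu$ for a character $\chi$ of finite order of $\A_f^\times/\Q^\times_{>0}$. Then \eqref{eq:ZG} gives $\pi_f\circ\alpha\simeq\pi_f\otimes\chi\circ\nu$.

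Finally, for $z\in\A_{K_0,f}^\times$ we have $\chi(z\bar z)=\omega(\tau^{-1}z)/\omega(z)$. If $\tau$ is trivial on $K_0$, this equals $1$. Otherwise, replacing $z$ by $\bar z$ fixes the left side and inverts the right side. In both cases, $\chi^2$ is trivial on the norms from $K_0$.
\end{proof}

\begin{proposition}\label{prop:conj}
There is an Artin motive $E$ of rank one over $K$, with trivial square, such that $\tau^*M(\pi_f,\xi)\simeq M(\pi_f,\xi)\otimes E$.
\end{proposition}

\begin{proof}
Let $(A,i,\lambda,\eta)$ be a point of $X_U$ over $(S,s)$. Consider
\[
\bigl(A,\ i\circ\tau,\ \lambda\circ i(\tau b)^{-1},\ \eta\circ\theta\bigr).
\]
Since $\tau$ preserves $K_0$, the action $i\circ\tau$ satisfies the condition on $\mathrm{Lie}(A)$ for the structure map $s\circ\tau$. The third entry is a polarization, because $b$ is totally positive. The fourth is a $K$-linear similitude for the new action and the new polarization, by Lemma \ref{lem:theta}. So this is a point of $X_{\alpha(U)}$ over $(S,s\circ\tau)$.

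The construction is reversible, and gives isomorphisms $X_U\simeq\tau^*X_{\alpha(U)}$ over $K$. They identify the universal abelian schemes up to isogeny, and they carry the Hecke correspondence of $g$ to that of $\alpha(g)$. A relative cycle which induces a projector $p$ of a tensor space pulls back to a relative cycle which induces $\theta p\theta^{-1}$. By Subsection \ref{ss:hecke}, we obtain
\[
\tau^*M(\pi_f,\xi)\simeq M(\pi_f\circ\alpha,\xi\circ\alpha).
\]
It remains to apply Lemmas \ref{lem:invariance} and \ref{lem:twist}.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
\emph{Step 1: normalization.} Write $\rho^c\simeq\rho^\vee\otimes\mu$. The representation $\rho$ is de Rham, and so is $\mu|_{G_F}$, which occurs in $\rho\otimes\rho^c$. The character $\beta=\det(\rho)\mu^{(1-n)/2}$ of $G_F$ satisfies $\beta\beta^c=\mu$. By (R3), we may twist $\rho$ by $\beta^{-1}\epsilon^{(1-n)/2}$, and $\pi'$ accordingly. We may thus assume that $\rho^c\simeq\rho^\vee\otimes\epsilon^{1-n}$.

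\emph{Step 2: the field $K$.} Let $P$ be the product of $2$, of $\ell$, and of the primes above which $F'$, $\rho$ or $\pi'$ ramifies. By Dirichlet's theorem, choose distinct primes $p_0,p_1,p_2$ not dividing $P$, with
\[
p_0\equiv-1\ (8P),\qquad p_1\equiv-1\ (4p_0),\qquad p_2\equiv-1\ (4p_1),\qquad p_2\equiv1\ (p_0).
\]
Put $K_j=\Q(\sqrt{-p_j})$ and $K=F'K_0K_1K_2$. This is a CM field, Galois over $F$, with $K^+\neq\Q$. The prime divisors of $P$ split in $K_0$. The primes $p_0$, $p_1$, $p_2$ split in $K_1$, $K_2$, $K_0$ respectively. So all these primes are split in the sense of Subsection \ref{ss:shin}.

The group $\Gal(K/F')$ is generated by inertia groups above the $p_j$, where $\rho$ and $\pi'$ are unramified. Hence $\rho|_{G_K}$ is irreducible, and the base change of $\pi'$ to $K$ is cuspidal \cite{AC89}. Let $\Pi$ be the dual of this base change. It is conjugate self-dual, satisfies \eqref{eq:split}, and has $r_\iota(\Pi^\vee)\simeq\rho|_{G_K}$. By strong multiplicity one, it is invariant under $\Gamma=\Gal(K/F)$. The group $\Gamma$ preserves $K_0$.

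\emph{Step 3: the character $\psi$.} By (R3), there is a motive $L$ over $K_0$ with realization $\chi_\psi^{-1}$. If $\Gamma$ acts trivially on $K_0$, then $\tau^*L_K\simeq L_K$ for all $\tau\in\Gamma$. Otherwise, the restriction to $\A_{K_0}^\times$ of the central character of $\Pi$ is invariant under $c$. It equals $\psi^c/\psi$, which $c$ inverts. So $\psi^c/\psi$ has trivial square, and the infinity type of $\psi$ is a power of the norm. We then take for $L$ a Tate twist of an Artin motive. In both cases, $\tau^*L_K$ and $L_K$ differ by an Artin motive of rank one with trivial square.

\emph{Step 4: descent.} Put $M=M(\pi_f,\xi)\otimes L_K$. By Proposition \ref{prop:rank}, $H_\iota(M)\simeq\rho|_{G_K}$. Let $\tau\in\Gamma$. By Proposition \ref{prop:conj} and Step 3, $\tau^*M\simeq M\otimes E$, where $E$ is an Artin motive of rank one with trivial square. Since $\rho$ is a representation of $G_F$, the motives $\tau^*M$ and $M$ have isomorphic realizations. Taking determinants, we see that $E^{\otimes n}$ is trivial. As $n$ is odd, $E$ is trivial. Lemma \ref{lem:descent} now applies.
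\end{proof}

\section{The motives of symplectic representations}\label{sec:sympl}

\noindent In even dimension, scaling a hermitian form does not change its determinant modulo norms, and the proof of Lemma \ref{lem:theta} fails. We turn to orthogonal Shimura varieties, which are defined over the totally real field itself.

\subsection{Statement of the result}
Let $F$ be totally real of degree $d>1$, and let $n=2r\geq4$. Let $\pi$ be a regular algebraic cuspidal representation of $\GL_n(\A_F)$ of \emph{symplectic type}: this means that $L(\pi,\Lambda^2,s)$ has a pole at $s=1$. Its infinitesimal character at a real place $\sigma$ consists of numbers
\[
a_{1,\sigma}>\dots>a_{n,\sigma}\quad\text{in }\tfrac12+\Z,\qquad a_{n+1-i,\sigma}=-a_{i,\sigma}.
\]

\begin{theorem}\label{thm:sympl}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $d\,r(r+1)/2$ is odd;
\item[(b)] $a_{j,\sigma}-a_{j+1,\sigma}\geq2$ for some $\sigma$ and some odd $j$;
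\item[(c)] at some finite place, the Langlands parameter of $\pi$ contains an irreducible symplectic representation with odd multiplicity.
\end{enumerate}
Then $\pi$ has an Andr\'e motive over $F$. If $n=4$, it has a Grothendieck motive over $F$.
\end{theorem}

\subsection{The endoscopic cohomology}
Put $m=r+1$ and $N=2m-1=n+1$, and fix a real place $\sigma_0$, by which we embed $F$ in $\C$. In case (b), we may assume $j\leq r$ by symmetry. We then put $j_\sigma=j$ at one place $\sigma$ as in (b), and $j_\sigma=0$ elsewhere. If (a) holds, or if (b) fails, we put instead $j_\sigma=0$ for all $\sigma$. Define
\[
a'_\sigma=a_{1,\sigma}+1\ \text{ if }j_\sigma=0,\qquad a'_\sigma=a_{j_\sigma,\sigma}-1\ \text{ otherwise}.
\]
Let $b_{1,\sigma}>\dots>b_{m,\sigma}>0$ be the numbers $a'_\sigma,a_{1,\sigma},\dots,a_{r,\sigma}$ in decreasing order. They are distinct, and $a'_\sigma$ has index $j_\sigma+1$.

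Fix a finite place $u$ at which $\pi$ is unramified. By \cite{Clo86}, there is a cuspidal representation $\pi'$ of $\PGL_2(\A_F)$ which is square integrable at $u$, and which lies at each $\sigma$ in the discrete series of infinitesimal character $\pm a'_\sigma$. Then $\phi=\pi\boxplus\pi'$ is a generic parameter for $\SO_{2m+1}$. Let $s\in\Sp_{2m}(\C)$ act by $-1$ on the first summand and by $1$ on the second.

We recall the classification for this parameter \cite{Art13,Ish}. Let $\mathfrak S_v$ be the component group of the centralizer of $\phi_v$ in $\Sp_{2m}(\C)$. It is a vector space over $\mathbb F_2$, with a basis indexed by the distinct irreducible symplectic summands of $\phi_v$. The coordinates of $s$ are the multiplicities of these summands in the parameter of $\pi_v$. The characters $\eta_v$ of $\mathfrak S_v$ index the members $\Sigma_v$ of the packets of $\phi_v$ on the groups $\SO(V_v)$, for $V_v$ of dimension $2m+1$ and determinant $1$. Take a family $(\eta_v)$, trivial almost everywhere. The spaces $V_v$ come from a global space $V$ if and only if $\prod_v\eta_v(-1)=1$. In that case, $\bigotimes_v\Sigma_v$ has automorphic multiplicity one if $\prod_v\eta_v(s)=1$, and zero otherwise. Every discrete automorphic representation of $\SO(V)$ which has the Satake parameters of $\phi$ almost everywhere arises in this way.

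At a real place $\sigma$, the basis $e_1,\dots,e_m$ of $\mathfrak S_\sigma$ is indexed by the $b_{i,\sigma}$. A member of a packet is a discrete series representation. It is given by a decomposition of $V_\sigma$ into a positive line and definite planes of signs $t_1,\dots,t_m$, the Harish-Chandra parameter being $b_{i,\sigma}$ on the $i$-th plane. The generic member is the one for which all simple roots are non-compact, that is, $t_i=(-1)^{m+1-i}$. In general (see \cite[\S12]{GP92}),
\begin{equation}\label{eq:real}
\eta_\sigma(e_i)=(-1)^{m+1-i}\,t_i .
\end{equation}
The element $s$ is the sum of the $e_i$ with $i\neq j_\sigma+1$. So for the positive definite space,
\[
\eta_\sigma(s)=(-1)^{r(r+1)/2+j_\sigma}.
\]
In signature $(N,2)$ there are $m$ members $\Sigma^{(1)},\dots,\Sigma^{(m)}$, where $\Sigma^{(i)}$ has $t_i$ as its only negative sign.

We can choose characters $\eta_v$ at the finite places $v\neq u$ so that
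\begin{equation}\label{eq:sign}
\prod_\sigma(-1)^{r(r+1)/2+j_\sigma}\prod_{v\nmid\infty,\ v\ne u}\eta_v(s)=-1 .
\end{equation}
Indeed, if (a) or (b) holds, the trivial characters will do. Otherwise $s\neq0$ in $\mathfrak S_v$ for a place $v$ as in (c), and we take $\eta_v(s)=-1$ there. The group $\mathfrak S_u$ has order two and is generated by $-1$, and $s$ is trivial in it. We use $\eta_u$ to arrange that the $V_v$ come from a global space $V$, of signature $(N,2)$ at $\sigma_0$ and positive definite at the other real places. Put $\Sigma_f=\bigotimes_{v\nmid\infty}\Sigma_v$.

Let $G=\Res_{F/\Q}\SO(V)$, and let $D$ be the space of oriented negative planes in $V_{\sigma_0}$. The Shimura varieties $X_U$ of $(G,D)$ are defined over $F$ and have dimension $N$. They are projective, since $d>1$. Let $\xi=\bigotimes_\sigma\xi_\sigma$ be the irreducible representation of $G_{\Qb}$ with infinitesimal character $(b_{i,\sigma})$. Define $R:=R(\Sigma_f,\xi)$ by \eqref{eq:R}.

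\begin{proposition}\label{prop:hodge}
The space $R$ lies in degree $N$ and has dimension $n$. Its Hodge types are
\[
(N/2+a_{i,\sigma_0},\,N/2-a_{i,\sigma_0}),\qquad1\leq i\leq n.
\]
If $\xi'$ is irreducible and not isomorphic to $\xi$, then $R(\Sigma_f,\xi')=0$.
\end{proposition}

\begin{proof}
By \eqref{eq:real} and \eqref{eq:sign}, the automorphic representations with finite part $\Sigma_f$ are those whose component at $\sigma_0$ is $\Sigma^{(i)}$, with $i\neq j_{\sigma_0}+1$. Each has multiplicity one, and each has the infinitesimal character of $\xi$. The restriction of $\Sigma^{(i)}$ to the identity component is the sum of two discrete series representations. They contribute one dimension each to the relative Lie algebra cohomology, in degree $N$, with Hodge types $(N/2\pm b_{i,\sigma_0},N/2\mp b_{i,\sigma_0})$; see \cite{BR94}. Matsushima's formula gives the result.
\end{proof}

The datum $(G,D)$ has a cover of Hodge type. The form $\Tr_{F/\Q}$ makes $V$ a rational quadratic space $V_\Q$ with exactly two negative directions. Let $\widetilde G$ be the inverse image of $G$ in $\GSpin(V_\Q)$. It is a central extension of $G$ by $\Gm$. The Kuga-Satake construction gives a Shimura datum of Hodge type for $\widetilde G$, with reflex field $F$. By Hilbert's Theorem 90, $\widetilde G\to G$ is surjective on rational, local and adelic points. So automorphic forms on $G$ are the same as automorphic forms on $\widetilde G$ which are invariant under the central $\A^\times$, and $R$ can be computed on the Shimura varieties $\widetilde X_U$ of $\widetilde G$.

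Choose a tensor space $T$ of weight zero for $\widetilde G$ which contains $\xi$, say with multiplicity $a$. By Proposition \ref{prop:hodge}, the Grothendieck motive $M(\Sigma_f,T)$ over $F$ has realization $R^{\oplus a}$. In particular, $R$ is de Rham. Its Hodge-Tate weights for the embedding $\iota^{-1}\sigma_0$ are the numbers $N/2+a_{i,\sigma_0}$.

\subsection{The Galois representation}

\begin{lemma}\label{lem:group}
Let $R$, $\rho$, $\rho'$ be Hodge-Tate representations of $G_F$ over $\Qb_\ell$, with $\rho$ irreducible and $\rho'$ semisimple of dimension two. Suppose that:
\begin{enumerate}
\item for each $\gamma\in G_F$, every eigenvalue of $\gamma$ on $R$ is an eigenvalue of $\gamma$ on $\rho\oplus\rho'$;
\item for some embedding of $F$, the Hodge-Tate weights of $\rho\oplus\rho'$ are distinct, those of $R$ and of $\rho$ are the same multiset, and those of $\rho'$ have odd sum.
\end{enumerate}
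Then $R\simeq\rho$.
\end{lemma}

\begin{proof}
It is enough to treat the semisimplification of $R$. Let $\mathcal G$ be the Zariski closure of the image of $G_F$ on $R\oplus\rho\oplus\rho'$. It is reductive, and (1) holds for all its elements. After extending scalars, choose a maximal torus $\mathcal T$ containing the Hodge-Tate cocharacter of the given embedding, and a Borel subgroup $\mathcal B\supset\mathcal T$.

By (1) and the irreducibility of the variety $\mathcal T$, every weight of $\mathcal T$ on $R$ is a weight on $\rho\oplus\rho'$. By (2), the weights on $\rho\oplus\rho'$ are distinct, and those on $R$ are exactly those on $\rho$. So $R$ and $\rho$ have the same restriction to $\mathcal G^0$, and this restriction is multiplicity free. Let $W$ be one of its irreducible summands in $\rho$, and let $\mathcal H\subset\mathcal G$ be the stabilizer of $W$. Clifford theory gives
\[
\rho=\Ind_{\mathcal H}^{\mathcal G}W,\qquad R\simeq\Ind_{\mathcal H}^{\mathcal G}(W\otimes\chi),
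\]
for a character $\chi$ of $\mathcal H/\mathcal G^0$. We show that $\chi=1$.

Each class in $\mathcal H/\mathcal G^0$ contains an element $\gamma$ normalizing $\mathcal B$ and $\mathcal T$. It fixes the highest weight $w$ of $W$, and acts on the highest weight line by a scalar $x$. For $t\in\mathcal T$, the number $\chi(\gamma)x\,w(t)$ is then an eigenvalue of $\gamma t$ on $R$. On the other hand, $\gamma$ permutes the weight lines of $\rho\oplus\rho'$. So the characteristic polynomial of $\gamma t$ on $\rho\oplus\rho'$ is
\[
\prod_O\Bigl(X^{|O|}-x_O\prod_{w'\in O}w'(t)\Bigr),
\]
where $O$ runs over the orbits of $\gamma$ and the $x_O$ are constants. One of these factors must vanish at $\chi(\gamma)x\,w(t)$ for all $t$. For the corresponding orbit, $w$ is the average of the elements of $O$, and $(\chi(\gamma)x)^{|O|}=x_O$.

Suppose that $O$ consists of weights of $\rho'$. It cannot have one element, because $w$ is not a weight of $\rho'$. It cannot have two, because the sum of their Hodge-Tate weights is odd. So $O$ consists of weights of $\rho$. Choose a Euclidean norm on the characters of $\mathcal T$ which is invariant under the normalizer of $\mathcal T$ in $\mathcal G$. All summands of $\rho|_{\mathcal G^0}$ are conjugate, so all weights of $\rho$ have norm at most that of $w$. By strict convexity, $O=\{w\}$. Then $x_O=x$, and $\chi(\gamma)=1$.
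\end{proof}

\begin{proposition}\label{prop:galois}
For every $\iota$, we have $R^{\sss}\simeq r_\iota(\pi)\otimes\epsilon^{-1}$.
\end{proposition}

\begin{proof}
By (R1), and by (R2) applied to $M(\Sigma_f,T)(1)$, we may assume that $r_\iota(\pi)$ is irreducible. Put $\rho=r_\iota(\pi)\otimes\epsilon^{-1}$ and $\rho'=r_\iota(\pi')\otimes\epsilon^{-r}$.

We use the congruence relation conjectured in \cite{BR94}, which is proved for Shimura varieties of Hodge type in \cite{Wu,DvHKZ}: for almost all places $v$ of the reflex field, Frobenius at $v$ is annihilated on \'etale cohomology by the Hecke polynomial. We only need a power of that polynomial to annihilate it. This weaker statement passes from constant torsion coefficients to $\xi$, by raising the level at $\ell$ and using the Hochschild-Serre spectral sequence.

Apply this to $\widetilde X_U$. On $\widehat G$, the minuscule representation defining the Hecke polynomial is the standard representation of the factor $\Sp_{2m}$ indexed by $\sigma_0$. So on $\Sigma_f$, the roots of the polynomial are $q_v^{N/2}$ times the Satake parameters of $\pi_v$ and of $\pi'_v$. These are the eigenvalues of Frobenius on $\rho\oplus\rho'$. By Chebotarev's theorem, condition (1) of Lemma \ref{lem:group} holds. For the embedding $\iota^{-1}\sigma_0$, the weights of $\rho$ are the $N/2+a_{i,\sigma_0}$, and those of $\rho'$ are $N/2\pm a'_{\sigma_0}$. As $N$ is odd, condition (2) holds too.
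\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sympl}, for Andr\'e motives]
Let $p$ be a $\widetilde G$-equivariant projector of $T$ onto one copy of $\xi$. It commutes with the Hecke and Galois actions, and it cuts $R$ out of the realization of $M(\Sigma_f,T)$. It suffices to show that its action is motivated over $\C$, since a Galois invariant motivated class is defined over $F$.

View $p$ as a flat section of the relative cohomology of a fibre power $\mathcal A'$ of the abelian scheme over $\widetilde X_U$. On each fibre it is a linear combination of Hodge classes, hence it is motivated \cite[Thm.~0.6.2]{And96}. Restrict from $\mathcal A'$ to one fibre above each connected component. This is a morphism of Andr\'e motives, whose image contains $p$ by the degeneration of the Leray spectral sequence. The category of Andr\'e motives is semisimple, so $p$ lifts to a motivated class on $\mathcal A'$. View this class as a relative correspondence, and compose it on both sides with the projector defining $T$. The result induces $p$ on the local system, hence on its cohomology.

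Thus $R$ is the realization of an Andr\'e motive $M$, and $M(1)$ is a motive for $\pi$.
\end{proof}

\subsection{The algebraicity of the projector in rank four}
Let now $n=4$, so that $\dim V=7$. We have $j_\sigma\in\{0,1\}$, and in both cases $b_{1,\sigma}=b_{2,\sigma}+1$. So the highest weight of $\xi_\sigma$ has the form $(l,l,l')$, with integers $l\geq l'\geq0$. This allows us to avoid exceptional Hodge classes.

\begin{lemma}\label{lem:branch}
Embed $\Spin_7$ in $\GL_8$ by the spin representation. For integers $l\geq l'\geq0$, there is a self-dual irreducible representation of $\GL_8$ in which the representation of $\Spin_7$ of highest weight $(l,l,l')$ occurs exactly once.
\end{lemma}

\begin{proof}
Number the weights $w_1,\dots,w_8$ of the spin representation so that
\[
w_1=-w_8=\tfrac12(1,1,1),\qquad w_2=-w_7=\tfrac12(1,1,-1).
\]
For $x,y\geq0$, consider the representation of $\GL_8$ of highest weight $(x+y,y,0,0,0,0,-y,-x-y)$. It is self-dual. Its highest vector $v$ has weight $\lambda=(x+2y,x+2y,x)$ for $\Spin_7$. The representation is generated from $v$ by the elementary matrices $E_{ji}$ with $i<j$, and with $i\leq2$ or $j\geq7$. For these, $w_i-w_j$ is a non-zero sum of positive roots of $\Spin_7$. So $\lambda$ is the highest weight of the restriction, and it occurs once. If $l-l'$ is even, take $x=l'$ and $y=(l-l')/2$.

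Among these matrices, only $E_{21}$ and $E_{87}$ lower the weight by the simple root $\alpha=(0,0,1)$. If $x\geq1$, the vectors $E_{21}v$ and $E_{87}v$ are linearly independent, so the weight $\lambda-\alpha$ has multiplicity two. It has multiplicity one in the irreducible representation of highest weight $\lambda$. Hence the representation of highest weight $\lambda-\alpha$ occurs exactly once. If $l-l'$ is odd, take $x=l'+1$ and $y=(l-l'-1)/2$.
\end{proof}

\subsubsection{An auxiliary datum}
We use the twist by a CM field of Shimura and Deligne \cite[2.3]{Del79}. Choose an imaginary quadratic field $K_0$, and put $K=FK_0$ and $B=C^+(V)\otimes_FK$. This is a central simple algebra of degree $8$ over $K$. Let $c$ act on it through $K$, and let $*$ be the tensor product of the main involution of the Clifford algebra and of $c$. Put
\[
\GU(B)=\{g\in B^\times:g^*g\in\Gm\},\qquad G'=\bigl(\GU(B)\cap K^\times\!\cdot\GSpin(V)\bigr)^0.
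\]
We regard these as groups over $\Q$, acting on $B$ on the left. The adjoint group of $G'$ is $G$.

For $z\in D$, let $J_z\in C^+(V_{\sigma_0})$ be the product of the vectors of an oriented orthonormal basis of $z$. Fix a square root $i$ of $-1$ in $K_0\otimes\R$. The elements
\[
J_z^\pm=(J_z,\pm i,\dots,\pm i)\in B_{\sigma_0}\times\prod_{\sigma\neq\sigma_0}B_\sigma
\]
are complex structures on $B\otimes\R$, and belong to $G'(\R)$. Fix one of them, $J=J_z^+$. The involution $x\mapsto J^{-1}x^*J$ is positive. So if $b\in B$ satisfies $b^*=-b$ and is close to $J^{-1}$, the form $\Tr_{B/\Q}(bx^*y)$ polarizes $J$. The conjugacy class of $J$ thus defines a Shimura datum of Hodge type for $G'$, with reflex field contained in $K$. It lies inside a PEL datum of type A for $\GU(B)$. On its Shimura varieties, every $\GU(B)$-morphism between tensor spaces of $B$ is therefore algebraic.

Over $\Qb$, the group $B^\times$ is a product of copies of $\GL_8$, indexed by the embeddings of $K$. For each $\sigma$ choose an embedding above it, and take the representation of that factor given by Lemma \ref{lem:branch} for $\xi_\sigma$. Let $\mathcal M$ be the tensor product of these representations. Realize it as a $B^\times$-summand of a tensor space of weight zero. The centre $K^\times$ acts trivially on $\mathcal M$. So $\mathcal M$ is a representation of $G$, and it contains $\xi$ exactly once.

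The map $c:B\to B$ normalizes $\GU(B)$. It induces an outer automorphism of each of the $d$ geometric factors $\GL_8$ of the unitary group, since it inverts their centres. By self-duality, there is a $\GU(B)$-isomorphism $\varepsilon:c\mathcal M\to\mathcal M$, and it is algebraic. As $c$ commutes with $\Spin(V)$, the map $\kappa=\varepsilon\circ c$ is a $G$-automorphism of $\mathcal M$. We scale $\varepsilon$ so that $\kappa$ is the identity on $\xi$.

\subsubsection{The projector}

\begin{proof}[Proof of Theorem \ref{thm:sympl}, for $n=4$]
Fix a small level $U$ with $\Sigma_f^U\neq0$. The Shimura varieties of $G'$ map to $X_{U,K}$ by finite \'etale morphisms defined over $K$. Composing with finitely many translations by $G(\A_f)$, we get a disjoint union $Y$ of such varieties and a surjective finite \'etale morphism $q:Y\to X_U$. From now on we regard $Y$ as a scheme over $F$. By Subsection \ref{ss:hecke}, $H^*(Y_{\overline F},q^*\mathcal M)$ is the realization of a Grothendieck motive over $F$.

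Let $e$ be an element of the Hecke algebra of $G$ which acts on $H^*(X_U,\mathcal M)$ as a primitive idempotent of type $\Sigma_f^U$. By Proposition \ref{prop:hodge}, its image is $R$, and $\kappa e=e$. Let $q_*$ be the trace map, divided by the degree of $q$ on each component of $X_U$. Then $q^*eq_*$ is a $G_F$-equivariant idempotent with image $R$. It suffices to prove that it is algebraic over $\C$: a representing cycle can then be chosen over $\overline F$ and averaged over its conjugates.

The manifold $Y(\C)$ has two halves, one for each embedding of $K$ above $\sigma_0$. On the first, each connected component is an arithmetic quotient of a component of $D$. The abelian scheme is given by the Hodge structures $(B,J_z^+)$, and $q$ has the form $z\mapsto[z,g]$. The second half is the complex conjugate of the first. Complex conjugation acts on $X_U(\C)$ by $[z,g]\mapsto[\bar z,g]$, where $\bar z$ is $z$ with the opposite orientation \cite{MS81}. As $-J_z^+=J_{\bar z}^-$, the second half has the same description as the first, with $J_z^-$ in place of $J_z^+$.

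Let $t$ be the Hecke operator of a double coset of $G(\A_f)$. Then $q^*tq_*$ is a linear combination of operators of the following kind. Two components of $Y(\C)$ are related by the finite \'etale correspondence $z\mapsto\gamma z$, for some $\gamma\in G(\Q)$, and the map on the coefficients $\mathcal M$ is the action of $\gamma$. Lift $\gamma$ to $\tilde\gamma\in\GSpin(V)(F)$.

If the two components lie in the same half, then $x\mapsto\tilde\gamma x$ is an isomorphism of Hodge structures from $(B,J_z^\pm)$ to $(B,J_{\gamma z}^\pm)$. It is equivariant for a sufficiently small arithmetic subgroup of $\Spin(V)$. So it comes from an isogeny of abelian schemes over a finite cover of the correspondence. This isogeny induces $\gamma$ on $\mathcal M$. The two diagonal blocks of $q^*tq_*$ are therefore algebraic.

If the components lie in different halves, then $x\mapsto\tilde\gamma\,c(x)$ is an isomorphism from $(B,J_z^\pm)$ to $(B,J_{\gamma z}^\mp)$. It comes from an isogeny for the same reason. This isogeny carries $\mathcal M$ to $c\mathcal M$, and its composite with $\varepsilon$ induces $\kappa\gamma$. The two off-diagonal blocks of $q^*\kappa tq_*$ are therefore algebraic.

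By linearity, both conclusions hold for $t=e$. Since $\kappa e=e$, all four blocks of $q^*eq_*$ are algebraic. So $R$ is the realization of a Grothendieck motive $M$ over $F$. By Proposition \ref{prop:galois}, $M(1)$ is a motive for $\pi$.
\end{proof}

\section{The motives of Galois representations and of Hilbert-Siegel forms}\label{sec:appl}

\noindent We now combine the two constructions with potential automorphy and with functoriality.

\subsection{Motives for Galois representations}
In the next statement, the words \emph{polarized}, \emph{regular} and \emph{pure} have the meaning of \cite{BLGGT,PT15}.

\begin{corollary}\label{cor:FM}
Let $F$ be totally real or CM, and let $n$ be odd.
\begin{enumerate}
\item Let $\ell\geq2(n+1)$ be unramified in $F$. Let $\rho:G_F\to\GL_n(\Qb_\ell)$ be polarized and unramified almost everywhere. Suppose that $\rho$ is crystalline above $\ell$, that its Hodge-Tate weights are distinct for each embedding and all lie in an interval $[a,a+\ell-2]$, and that $\bar\rho|_{G_{F(\zeta_\ell)}}$ is irreducible. Then $\rho$ is the realization of a Grothendieck motive over $F$.
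\item Let $\mathcal R$ be a pure, regular, polarized, weakly compatible system of rank $n$ over $F$, with at least one irreducible member. Then $\mathcal R$ is the system of semisimplified realizations of a Grothendieck motive over $F$.
\end{enumerate}
\end{corollary}

\begin{proof}
A non-degenerate pairing in odd dimension cannot be alternating, so the polarizations are totally odd. In (1), $\rho$ is potentially diagonalizable by \cite[Lemma~1.4.3]{BLGGT}. By \cite[Thm.~4.5.1]{BLGGT}, it becomes automorphic over a totally real or CM Galois extension $F'/F$. This extension can be chosen linearly disjoint from the field cut out by $\bar\rho$. Then $\rho|_{G_{F'}}$ is irreducible, and Theorem \ref{thm:odd} applies.

In (2), $\mathcal R$ is not a direct sum of smaller systems. By \cite[Thm.~2.1]{PT15}, it becomes automorphic over some $F'$ as above. By (R1), one of its members is irreducible on $G_{F'}$. Apply Theorem \ref{thm:odd} to this member. The other realizations are identified as in (R2).
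\end{proof}

\subsection{Motives for Hilbert-Siegel eigenforms}
Let $F$ be totally real of degree $d$. A cuspidal representation of $\Sp_{2g}(\A_F)$, resp.\ of $\PGSp_4(\A_F)\simeq\SO_5(\A_F)$, is \emph{of general type} if its transfer \cite{Art13} to $\GL_{2g+1}$, resp.\ to $\GL_4$, is cuspidal. Its standard, resp.\ spin, $L$-function is the $L$-function of this transfer.

\begin{corollary}\label{cor:standard}
Let $\pi$ be a cuspidal representation of $\Sp_{2g}(\A_F)$ of general type, in the discrete series at infinity. There is a Grothendieck motive $M$ of rank $2g+1$ over $F$ with $L(M,s)=L(\pi,\mathrm{std},s-g)$.
\end{corollary}

\begin{proof}
The transfer is self-dual and regular algebraic. Apply Corollary \ref{cor:clozel} and Remark \ref{rem:euler}.
\end{proof}

In genus two, we use the weights $k_{1,\sigma}\geq k_{2,\sigma}\geq0$ of \cite{Cav}: they are the highest weights of the coefficient system. When the central character is trivial, each $k_{1,\sigma}+k_{2,\sigma}$ is even.

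\begin{corollary}\label{cor:spin}
Under the hypotheses of Theorem \ref{thm3}, there is a Grothendieck motive $M$ of rank four over $F$ such that $L_v(M,s)=L(\pi_v,\mathrm{spin},s-\frac32)$ at every finite place $v$.
\end{corollary}

\begin{proof}
The transfer of $\pi$ to $\GL_4$ is of symplectic type. It is regular algebraic, with
\[
a_{1,\sigma}=\frac{k_{1,\sigma}+k_{2,\sigma}+3}2,\qquad a_{2,\sigma}=\frac{k_{1,\sigma}-k_{2,\sigma}+1}2 .
\]
As $r=2$, condition (a) of Theorem \ref{thm:sympl} says that $d$ is odd. As $a_{1,\sigma}-a_{2,\sigma}=k_{2,\sigma}+1$, condition (b) says that $k_{2,\sigma}\neq0$ for some $\sigma$. The parameter of a square integrable representation is a sum of distinct irreducible symplectic representations, so it satisfies (c). We conclude by Theorem \ref{thm:sympl} and Remark \ref{rem:euler}.
\end{proof}

\begin{remark}
If $k_{2,\sigma}=0$ for all $\sigma$, the weight is completely irregular of corank at least one, in the terminology of \cite{Cav}. The weights $0$ and $1$ then occur in the boundary motive. So Corollary \ref{cor:spin} covers every weight for which the intersection motive is constructed there.
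\end{remark}

\end{document}
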